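# Erdős's bipartization problem for graphs of large odd girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős asked whether every graph on $(2k+1)t$ vertices with no odd cycle shorter than $2k+1$ can be made bipartite by deleting at most $t^2$ edges. We prove this for all sufficiently large $k$ and all $t$. The balanced blow-up of $C_{2k+1}$ is the only extremal graph, and we prove a stability estimate of optimal order. We deduce the same sharp bound for large graphs that exclude a single colour-critical 3-chromatic graph of large odd girth.

## 1. Introduction

Let $\beta(G)$ be the least number of edges whose deletion makes $G$ bipartite. Throughout, $g$ is odd and $\mathcal G_g$ is the class of graphs with no odd cycle of length less than $g$.

The *balanced blow-up* of $C_g$ has $g$ independent sets of a common size $t$, with cyclically consecutive sets completely joined. It lies in $\mathcal G_g$ and has $\beta=t^2$: each of its $t^g$ cycles of length $g$ must lose an edge, and each edge lies in $t^{g-2}$ of them. Erdős [4] (see also [2]) asked whether this example is the worst.

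**Problem (Erdős).** For odd $g\ge5$, does every $n$-vertex graph $G\in\mathcal G_g$ satisfy $\beta(G)\le n^2/g^2$?

### Previous results

Bollobás, Erdős, Simonovits and Szemerédi [3] proved $\beta(G)=O(n^2/g)$. Győri, Kostochka and Łuczak [9] proved $\beta(G)\le200(n/g)^2\ln^2(10n/g)$. Komlós [10] found the correct order, $\beta(G)=O(n^2/g^2)$.

The case $g=5$ is Erdős's $n^2/25$ conjecture for triangle-free graphs. There Balogh, Clemen and Lidický [1] proved the bound $n^2/23.5$. A computer-assisted preprint of Ferudun [7] comes closer to $1/25$ and obtains the sharp bound for $n=5,10,\dots,200$.

To my knowledge, the sharp constant was not known for any $g$, or asymptotically as $g\to\infty$.

### New results

A *$g$-layering* of $G$ is a partition $(L_i)_{i\in\mathbb Z_g}$ of $V(G)$ in which every edge joins consecutive layers. Equivalently, it is a homomorphism to $C_g$. Let $\tau_g(G)$ be the least number of vertices whose deletion leaves a graph with a $g$-layering.

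**Theorem 1.** There is an absolute constant $c>0$ such that, for every odd $g\ge1/c$ and every $n$-vertex $G\in\mathcal G_g$,
$$\beta(G)\le\frac{n\,(n-c\,\tau_g(G))}{g^2}.$$
In particular $\beta(G)\le n^2/g^2$, with equality only for the balanced blow-up of $C_g$.

The linear dependence on $\tau_g$ is optimal. Take the disjoint union of a balanced blow-up on $(1-\varepsilon)n$ vertices and a graph on $\varepsilon n$ vertices with girth at least $g$ and independence ratio at most $1/6$. Then $\tau_g\ge\varepsilon n/2$ and $\beta\ge(1-2\varepsilon)n^2/g^2$.

The threshold $1/c$ is effective but very large. Theorem 1 leaves finitely many values of $g$ open, including $g=5$. The next bound is explicit and asymptotically sharp.

**Theorem 2.** For every odd $g\ge19$, every $n$-vertex $G\in\mathcal G_g$ satisfies
$$\beta(G)\le\frac{n^2}{(g-5)(g-18)}.$$

For large $n$ it suffices to exclude a single graph.

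**Theorem 3.** Let $g\ge1/c$ be odd. Let $H$ be a graph whose shortest odd cycle has length $g-2$ and which becomes bipartite on deleting some edge. For $n\ge n_0(H)$, every $H$-free $n$-vertex graph $G$ satisfies $\beta(G)\le n^2/g^2$, with equality only for the balanced blow-up of $C_g$.

This covers $H=C_{g-2}$ and the theta graphs $\theta(1,q,r)$ of odd girth $g-2$.

### Method

The plan resembles that of Fang and Lin's work on non-bipartite theta-free graphs [6], whose common-neighbourhood method we use in Section 5. They anchor an extremal graph at a shortest odd cycle and use extremality to tie the exceptional vertices to that cycle. They then force the exact structure by building paths through common neighbourhoods of high-degree vertices.

Their starting point, Erdős–Simonovits stability, is unavailable here because our graphs may have very small density. Instead we choose the shortest odd cycle in a metric that depends on the degrees, and use it to map the graph to a disc (Section 3). A minimal counterexample then lies close to this cycle (Section 4), and a common-neighbourhood argument gives the exact result (Section 2).

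Other ideas are borrowed as well. The rounding combines the random hyperplanes of Goemans and Williamson [8] with Trevisan's recursive partial colouring [11]. Fourier coefficients of distance functions are a familiar device in work on Gromov's filling area problem. Ball growing is the classical tool for the present problem.

**Notation.** We write $\operatorname{dist}$ for ordinary graph distance. All constants in $O(\cdot)$ are absolute. We often use that a closed walk of odd length contains an odd cycle.

## 2. Layered graphs

Let $m\ge3$ be odd. In an $m$-layering, deleting the edges between two consecutive layers leaves a bipartite graph. Hence
$$|L_i||L_{i+1}|\ge e(L_i,L_{i+1})\ge\beta(G)\quad\text{for all } i.\tag{1}$$
Put $K=10^5$.

**Lemma 4.** Let $G$ have $n$ vertices and an $m$-layering, and let $0<\ell\le\sqrt{\beta(G)}$. Then $n\ge m\ell$, with equality only if $G$ is a balanced blow-up of $C_m$. Moreover:

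(a) at most $K(n-m\ell)$ vertices have degree less than $1.9\ell$;

(b) at most $K(n-m\ell)/\ell$ layers have more than $1.1\ell$ vertices.

*Proof.* Put $x_i=|L_i|/\ell$ and $z_i=x_i+x_{i+1}-2$. By (1), $x_ix_{i+1}\ge1$. Thus
$$z_i\ge\frac{(x-1)^2}{x}\quad\text{for }x\in\{x_i,x_{i+1}\},\qquad\sum_i z_i=\frac{2(n-m\ell)}{\ell}.\tag{2}$$
So $n\ge m\ell$. Equality forces every $x_i=1$, and then (1) shows that consecutive layers are completely joined. If $x_i>1.1$ then $z_i>1/110$, which gives (b).

For (a), fix $i$ and put $z=z_{i-1}+z_i$. If $z>1/2500$, then $|L_i|\le(2+z)\ell\le5001z\ell$.

Otherwise $x_{i\pm1}\ge0.98$ by (2). For $j\in\{i-1,i\}$ we have $x_jx_{j+1}-1\le z_j+z_j^2/4\le2z_j$. By (1), at most $2z\ell^2$ pairs between $L_i$ and $L_{i-1}\cup L_{i+1}$ are non-edges. A vertex of $L_i$ with degree less than $1.9\ell$ lies in at least $0.06\ell$ of them, so there are at most $34z\ell$ such vertices. Summing over $i$ proves (a). ∎

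The next proposition upgrades a layering of nearly the right length to one of exactly the right length.

**Proposition 5.** There is an absolute $\eta>0$ with the following property. Let $g\ge m\ge9$ be odd, with $m\ge(1-\eta)g$. Let $G\in\mathcal G_g$ have $n\ge1$ vertices and an $m$-layering. If $\beta(G)=(1-\delta)n^2/g^2$ for a real number $\delta\le\eta$, then $\tau_g(G)\le2K\delta n$. In particular, $\delta\ge0$.

*Proof.* We take $\eta$ sufficiently small throughout. Put $\lambda=n/g$. Let $B$ be the set of vertices of degree less than $1.8\lambda$, and put $\mu=|B|/n$.

*A good window.* Apply Lemma 4 with $\ell=(1-\eta)\lambda$, so that $n-m\ell\le2\eta n$. We get $\mu\le2K\eta$, and only $O(\eta m)$ layers have more than $1.1\lambda$ vertices.

Consider the $m$ windows of seven consecutive layers. Fewer than half contain such a large layer, and at most half contain more than $14|B|/m$ vertices of $B$. After relabelling, each of $L_{-1},\dots,L_5$ has size at most $1.1\lambda$, and together they contain at most $15\mu\lambda\le0.1\lambda$ vertices of $B$.

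For $v\in L_0\cup\dots\cup L_4$, let $i(v)\in\{0,\dots,4\}$ be its layer. If $v\notin B$, then $v$ has at least $0.7\lambda$ neighbours in each adjacent layer. Put
$$X=(L_0\cup L_1)\setminus B,\qquad Y=(L_3\cup L_4)\setminus B.$$
Then
$$\text{any }x\in X\text{ and }y\in Y\text{ are joined in }G\text{ by a path of length }i(y)-i(x).\tag{3}$$
Indeed, walk forward from $x$, avoiding $B$, to layer $i(y)-2$. The vertex reached has a common neighbour with $y$, since $0.7+0.7>1.1$.

*A $g$-layering.* Form $G'$ by deleting those $L_0$–$L_1$ edges and $L_3$–$L_4$ edges that have both ends in $B$. At most $225\mu^2\lambda^2$ edges are deleted. We show that $G'$ has a $g$-layering.

Put $I=L_2\cup(B\cap(L_1\cup L_3))$ and $Q=G'-I$. In $G'$, all neighbours of $I$ lie in $I\cup X\cup Y$. For $v\in V(Q)$, let $j(v)\in\{3,\dots,m+1\}$ represent its layer modulo $m$. Then $j$ changes by exactly $1$ along each edge of $Q$. Define
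$$h(v)=\min\Big\{\,j(v)+g-m,\ \min_{y\in Y}\big(j(y)+\operatorname{dist}_Q(y,v)\big)\Big\}.$$
The function $h$ is 1-Lipschitz on $Q$, and $h\equiv j\pmod 2$. So $h$ changes by exactly $1$ along each edge of $Q$. Also $h\ge j$, and therefore $h(y)=j(y)=i(y)$ for $y\in Y$.

Let $x\in X$, so that $j(x)=m+i(x)$. If $y\in Y$ lies in the same component of $Q$ as $x$, then (3) gives a closed walk in $G$ of length
$$\operatorname{dist}_Q(y,x)+j(y)-i(x)\equiv m\pmod2.$$
This length is odd, hence at least $g$. It follows that $h(x)=g+i(x)$.

Extend $h$ to $I$ by $h(v)=i(v)$. Then $h\equiv i\pmod g$ on $I\cup X\cup Y$, so $h$ modulo $g$ is a $g$-layering of $G'$.

*Self-improvement.* We have $\beta(G')\ge(1-\xi)\lambda^2$, where $\xi=\delta+225\mu^2\le0.05$. Apply Lemma 4 to the $g$-layering of $G'$ with $\ell=\lambda\sqrt{1-\xi}$. It gives $\xi\ge0$, and so $n-g\ell\le\xi n$. Every vertex of $B$ has degree less than $1.9\ell$, so
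$$\mu\le K\xi=K\delta+225K\mu^2\le K\delta+\mu/2.$$
The last step uses $\mu\le2K\eta$. Since $G-B\subseteq G'$, we conclude that $\tau_g(G)\le\mu n\le2K\delta n$. ∎

## 3. Cutting a graph along a shortest odd cycle

In this section $G$ is connected and not bipartite. Its *double cover* $\widetilde G$ has vertices $v^+,v^-$ for each $v\in V(G)$, and edges $u^+v^-$ and $u^-v^+$ for each $uv\in E(G)$. It is connected and bipartite.

Given positive edge lengths on $G$, we regard each edge of $\widetilde G$ as an interval of the corresponding length. Let $D$ be the resulting path metric. Exchanging signs gives an isometry $x\mapsto\bar x$ of $\widetilde G$.

**Lemma 6.** Suppose the minimum length of an odd cycle is $\pi$, attained by $C$. Let $\gamma:\mathbb R/2\pi\mathbb Z\to\widetilde G$ parametrize the lift of $C$ at unit speed. There is a 1-Lipschitz map $F:\widetilde G\to\mathbb C$ with
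$$F(\bar x)=-F(x),\qquad F(\gamma(t))=e^{it}.$$
In particular $|F(x)|\ge1-D(x,\gamma)$.

*Proof.* First, $D(x,\bar x)\ge\pi$ for every point $x$. For a vertex, a path from $x$ to $\bar x$ projects to an odd closed walk. If $x$ is interior to an edge $pq$, a path from $x$ to $\bar x$ leaves through $p$, say, and enters the opposite edge through $\bar p$ or $\bar q$. Its length is at least $D(p,\bar p)$ or $D(q,\bar q)$, respectively.

Since $\gamma(t+\pi)=\overline{\gamma(t)}$, the triangle inequality now gives $D(\gamma(t),\gamma(t+u))=|u|$ for $|u|\le\pi$. Define
$$F(x)=-\frac14\int_0^{2\pi}D(x,\gamma(t))\,e^{it}\,dt.$$
Substituting $t+\pi$ for $t$ gives $F(\bar x)=-F(x)$. The identity $\int_{-\pi}^{\pi}|u|e^{iu}\,du=-4$ gives $F(\gamma(t))=e^{it}$. Finally, for every real $\alpha$,
$$\operatorname{Re}\big(e^{-i\alpha}(F(x)-F(x'))\big)\le\frac{D(x,x')}4\int_0^{2\pi}|\cos(t-\alpha)|\,dt=D(x,x').$$
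So $F$ is 1-Lipschitz. ∎

Now let $G\in\mathcal G_g$ have $n$ vertices, with $g\ge19$, and put $s=g-5$. For $\Delta>0$ define vertex weights
$$w(v)=\min\{2,\ \Delta/\deg(v)\}.$$
The minimum total weight of an odd cycle is continuous in $\Delta$. It tends to $0$ as $\Delta\to0$, and is at least $2g$ for large $\Delta$. Fix $\Delta$ so that this minimum equals $s$, and let $C$ attain it. Let $A\supseteq V(C)$ be the set of vertices with a neighbour on $C$. Put $a=|A|$ and $b=n-a$.

**Lemma 7.** $s\Delta\le2a$.

*Proof.* Suppose $u$ is adjacent to both ends of a subpath $P$ of $C$ with an odd number of edges. Then $P$ and $u$ form an odd closed walk, so $w(P)+w(u)\ge s$. Hence
$$w(V(C)\setminus V(P))\le2.\tag{4}$$

*Case 1: some six consecutive vertices of $C$ have total weight greater than $2$.* Delete them from $C$, leaving a path $P$ with ends $p,q$ and $w(P)<s-2$. It lifts to a path $\widetilde P$ from $p^+$ to $q^+$.

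Any path from $p^+$ to $q^+$ projects to an even walk, which the other seven edges of $C$ complete to an odd closed walk. So $\operatorname{dist}(p^+,q^+)\ge g-7$. Choose one vertex of $\widetilde P$ at each graph distance $0,1,\dots,g-7$ from $p^+$ in $\widetilde G$. These project to a set $T\subseteq V(P)$ of size $s-1$.

As $\widetilde G$ is bipartite, each of its vertices is adjacent to at most two chosen vertices. By (4), for each $u$ at most one of $u^+,u^-$ has a neighbour on $\widetilde P$. So each vertex of $G$ has at most two neighbours in $T$.

Also $\deg(v)\ge\Delta(2-w(v))$ for every $v$. This is trivial if $w(v)=2$, and otherwise follows from $1/w\ge2-w$. Therefore
$$2a\ge\sum_{v\in T}\deg(v)\ge\Delta\big(2(s-1)-(s-2)\big)=s\Delta.$$

*Case 2: every six consecutive vertices of $C$ have total weight at most $2$.* Then $|V(C)|\ge3s$, and $w(v)\deg(v)=\Delta$ for all $v\in V(C)$.

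The neighbours on $C$ of any vertex have total weight at most $6$. Indeed, if there are at least two, they cut $C$ into arcs. One of these arcs is odd, and (4) applies to it. Double counting gives
$$3s\Delta\le\sum_{v\in V(C)}w(v)\deg(v)\le6a.\qquad∎$$

Put $\kappa=\sqrt{1+\pi^2/4}<1.87$. The proof of Theorem 1 depends on the strict inequality $\kappa<2$.

**Lemma 8.**
$$\beta(G)-\beta(G-A)\le\frac{\Delta\,(a+\kappa b)}{2(g-18)}\le\frac{a\,(a+\kappa b)}{(g-5)(g-18)}.$$

*Proof.* Give the edge $uv$ length
$$L(uv)=\frac{\pi\,(w(u)+w(v))}{2s}\le\frac{2\pi}s.$$
Then $C$ is a shortest odd cycle and has length $\pi$. Take $F$ from Lemma 6 and put $r_0=1-4\pi/s>0$.

Every point on a lift of an edge meeting $A$ is within $4\pi/s$ of $\gamma$, so $|F|\ge r_0$ there. Let $f$ be $F/r_0$ followed by nearest-point projection onto the closed unit disc. Then $f$ is $(1/r_0)$-Lipschitz, $f(\bar x)=-f(x)$, and $|f|=1$ on the lifts of all edges meeting $A$.

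Choose independently a uniform $t\in(0,1)$ and a uniform line through the origin. Put
$$R=\{v:|f(v^+)|\le t\}\subseteq V(G)\setminus A.$$
Colour each $v\notin R$ by the side of the line containing $f(v^+)$. Colour $R$ by a fixed optimal 2-colouring of $G-A$, swapping its two colours with probability $1/2$. At most $\beta(G-A)$ edges inside $R$ are monochromatic.

For an edge $uv$, put $p=f(u^+)$ and $q=f(v^-)=-f(v^+)$, naming the ends so that $|p|\le|q|$. Let $\alpha\in[0,\pi]$ be the angle between $p$ and $q$, with $\alpha=0$ if $p=0$. The probability that $uv$ is monochromatic and not inside $R$ is
$$P_{uv}=\frac{|q|-|p|}2+\frac{|p|\,\alpha}\pi.$$

If $uv$ meets $A$, then $f$ maps the edge $u^+v^-$ into the unit circle. Hence $P_{uv}=\alpha/\pi\le L(uv)/(\pi r_0)$.

For a general edge, use polar coordinates $(r,\theta)$ on the straight segment from $p$ to $q$. Let $r_*\le|p|$ be the least radius on it. Since $\alpha\le\pi$,
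$$P_{uv}\le\frac{|p|+|q|-2r_*}2+\frac{r_*\alpha}\pi\le\int\Big(\frac{|dr|}2+\frac{r\,|d\theta|}\pi\Big)\le\sqrt{\frac14+\frac1{\pi^2}}\;|p-q|\le\frac{\kappa\,L(uv)}{\pi r_0}.$$
The third inequality is Cauchy–Schwarz.

Now sum over all edges, using $w(v)\deg(v)\le\Delta$:
$$\sum_{uv}P_{uv}\le\frac1{2sr_0}\Big(\sum_{v\in A}w(v)\deg(v)+\kappa\sum_{v\notin A}w(v)\deg(v)\Big)\le\frac{\Delta(a+\kappa b)}{2(s-4\pi)}.$$
Since $s-4\pi>g-18$, the first inequality of the lemma follows. The second follows from Lemma 7. ∎

**Proof of Theorem 2.** Use induction on $n$. Since $\beta$ is additive over components, we may assume that $G$ is connected and not bipartite. Lemma 8 and the induction hypothesis give
$$(g-5)(g-18)\,\beta(G)\le b^2+a^2+\kappa ab\le n^2.\qquad∎$$

## 4. Proof of Theorem 1

Fix $\eta$ from Proposition 5. Let $c>0$ be sufficiently small in terms of $\eta$ and $K$, and let $g\ge1/c$. Suppose that $G\in\mathcal G_g$ violates the inequality of Theorem 1 and has the least possible number $n$ of vertices. Put $\tau=\tau_g(G)$.

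For a nonempty $S\subseteq V(G)$, put $n'=n-|S|$ and $\tau'=\tau_g(G-S)$. Since $\tau\le\tau'+|S|$ and $\tau'\le n'$, we have $n\tau-n'\tau'\le n^2-n'^2$. Minimality therefore gives
$$\beta(G)-\beta(G-S)>(1-c)\,\frac{|S|\,(2n-|S|)}{g^2}.\tag{5}$$

In particular $G$ is not bipartite. It is also connected. Otherwise a smallest component $S$ would satisfy $\beta(G[S])>3(1-c)|S|^2/g^2$, contrary to minimality. So we may use $\Delta,w,C,A,a,b$ from Section 3, together with the metric $D$ and the map $F$ from the proof of Lemma 8.

**Step 1: $b<400cn$ and $\Delta\ge n/g$.**

Compare (5) for $S=A$ with Lemma 8. Since $(g-5)(g-18)\ge(1-23c)g^2$, we get
$$(1-24c)(a+2b)<a+\kappa b.$$
Thus $(2-\kappa)b<48cn$, and so $b<400cn$. The first inequality of Lemma 8, again with (5), gives $\Delta>2(1-c)(g-18)a/g^2\ge n/g$.

**Step 2: $\operatorname{dist}(v,C)=O(\sqrt c\,g)$ for every vertex $v$.**

Let $S_r$ be the set of vertices at graph distance at most $r$ from $v$. Put $n_r=|S_r|$, $\sigma=n/g^2$ and $j=\lceil20\sqrt c\,g\rceil$. Suppose that $S_{2j-1}$ misses $A$.

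For $r\le2j-1$ we have $n_r\le b\le n/2$. Also $2r+1<g$, so $G[S_r]$ is bipartite. Combining the better of its two proper colourings with an optimal colouring of $G-S_r$ shows that
$$\beta(G)-\beta(G-S_r)\le\tfrac12\,e(S_r,V(G)\setminus S_r).$$
By (5), $e(S_r,V(G)\setminus S_r)\ge\frac94\sigma n_r$.

For $r=0$ this gives $n_1\ge\sigma$. For $r\ge1$, the number of edges leaving $S_r$ is at most
$$(n_r-n_{r-1})(n_{r+1}-n_r)\le\tfrac14(n_{r+1}-n_{r-1})^2.$$
Hence $n_{r+1}\ge n_{r-1}+3\sqrt{\sigma n_{r-1}}$. By induction $n_{2i-1}\ge i^2\sigma$ for $i\le j$. So $n_{2j-1}\ge400cn>b$, a contradiction. Therefore $\operatorname{dist}(v,C)\le2j$.

**Step 3: $\operatorname{dist}(v,C_0)=O(c^{1/4}g)$ for every vertex $v$ and every odd cycle $C_0$.**

Edges have length at most $2\pi/s$. By Step 2, every point of $\widetilde G$ is within $\rho=O(\sqrt c)$ of $\gamma$. So $F$ never vanishes. The map $U=F/|F|$ satisfies $|U(x)-e^{it}|\le2\rho$ whenever $D(x,\gamma(t))\le\rho$. It follows that
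$$U(x)=U(x')\quad\Longrightarrow\quad D(x,x')=O(\rho).$$

The lift of $C_0$ is connected and invariant under $x\mapsto\bar x$. Its image under $U$ is a connected, centrally symmetric subset of the unit circle, and hence is the whole circle. So $v^+$ is within $D$-distance $O(\rho)$ of this lift. Projecting to $G$ gives a path $P$ from $v$ to $C_0$ with $w(P)=O(\sqrt c\,g)$.

Let $h=\operatorname{dist}(v,C_0)$. Choose $T\subseteq V(P)$ with one vertex at each distance $0,\dots,h-1$ from $v$. Every vertex has at most three neighbours in $T$, so $\sum_{u\in T}\deg(u)\le3n$. Also $1/w(u)\le1/2+\deg(u)/\Delta$. By Cauchy–Schwarz and Step 1,
$$h^2\le w(T)\sum_{u\in T}\frac1{w(u)}\le O(\sqrt c\,g)\,(h/2+3g).$$
Hence $h=O(c^{1/4}g)$.

**Step 4: $G$ has an $m$-layering for an odd $m$ with $(1-\eta)g\le m\le g$.**

Let $C_0$ be an odd cycle with the fewest edges, say $g'\ge g$. Apply Lemma 6 again, now giving every edge length $\pi/g'$. By Step 3, the resulting map $F_0$ satisfies $|F_0|\ge1-O(c^{1/4})\ge1-\eta/2$ everywhere.

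Choose $m=2k+1$ with $(1-\eta)g\le m\le(1-\eta/2)g$. The argument of $F_0$ changes by at most $\pi/m$ along each edge of $\widetilde G$. Put
$$\varphi(v)=\frac m{2\pi}\arg F_0(v^+)\in\mathbb R/m\mathbb Z.$$
Since $F_0(v^-)=-F_0(v^+)$, every edge $uv$ has $\varphi(v)-\varphi(u)\in[k,k+1]$ modulo $m$. Thus $\lfloor\varphi(v)\rfloor-\lfloor\varphi(u)\rfloor$ is $k$ or $k+1$ modulo $m$. So $v\mapsto2\lfloor\varphi(v)\rfloor$ is an $m$-layering.

**Conclusion.** Write $\beta(G)=(1-\delta)n^2/g^2$. As $G$ is a counterexample, $\delta<c\tau/n\le c\le\eta$. Proposition 5 gives
$$\tau\le2K\delta n<2Kc\,\tau\le\tau,$$
a contradiction. This proves the inequality.

If $G\in\mathcal G_g$ has $\beta(G)=n^2/g^2$, the inequality forces $\tau_g(G)=0$. Lemma 4 with $\ell=n/g$ then shows that $G$ is the balanced blow-up of $C_g$. ∎

## 5. Proof of Theorem 3

We use the following form of the removal lemma, due to Erdős, Frankl and Rödl [5]. *If $H$ and $J$ are fixed and $H$ has a homomorphism to $J$, then every $H$-free $n$-vertex graph can be made $J$-free by deleting $o(n^2)$ edges.*

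Let $ab$ be an edge such that $H'=H-ab$ is bipartite. Then $\operatorname{dist}_{H'}(a,b)=g-3$. For each even $p$ with $2\le p\le g-3$, assign *levels* in $\{0,\dots,p\}$ as follows. A vertex at distance $r\le p$ from $a$ in $H'$ gets level $r$. Any other vertex gets level $p$ if it is in the colour class of $a$, and level $p-1$ otherwise.

Edges of $H'$ join consecutive levels, $b$ has level $p$, and only $a$ has level $0$. In particular $H$ has a homomorphism to $C_{p+1}$.

Let $n\to\infty$, put $\lambda=n/g$, and let $G$ be an $H$-free $n$-vertex graph with $\beta(G)\ge\lambda^2$. We show that $G$ is the balanced blow-up.

**Approximate structure.** Deleting $o(n^2)$ edges puts $G$ in $\mathcal G_g$. By Theorem 1, deleting a further $o(n)$ vertices leaves a graph with a $g$-layering and $\beta\ge(1-o(1))\lambda^2$. By (1) and (2), its layers have size $(1+o(1))\lambda$, and only $o(n^2)$ pairs between consecutive layers are non-edges.

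Discarding $o(n)$ more vertices gives disjoint sets $U_i$ $(i\in\mathbb Z_g)$ of size $(1+o(1))\lambda$ such that each vertex of $U_i$ is adjacent to all but at most $\omega=o(n)$ vertices of $U_{i-1}\cup U_{i+1}$.

Put $t=|V(H)|(\omega+1)=o(n)$. Suppose that $H-a$ or $H-\{a,b\}$ is given a $g$-layering, and each vertex in layer $i$ is given a list of at least $t$ vertices of $U_i$. Then this graph embeds greedily in $G$, respecting the lists and avoiding prescribed images of the removed vertices.

**Claim A.** If a vertex $x$ has at least $t$ neighbours in each of $U_i$ and $U_j$, where $i\ne j$, then $j-i=\pm2$.

Otherwise the odd arc of $C_g$ from $i$ to $j$ has $p$ vertices, with $p$ even and $2\le p\le g-3$. Send $a$ to $x$, and send levels $1,\dots,p$ to the successive sets along this arc. Restrict the lists of the $H$-neighbours of $a$ to $N(x)$. This embeds $H$, a contradiction.

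No three elements of $\mathbb Z_g$ differ pairwise by $\pm2$. So we can partition $V(G)$ into sets $L_i\supseteq U_i$ such that each $x\in L_i$ has fewer than $t$ neighbours in $U_j$ whenever $j\ne i\pm1$. Call an edge *wrong* if it does not join consecutive sets $L_i$. Each vertex lies in $o(n)$ wrong edges. Let $B$ be the set of vertices of degree less than $1.8\lambda$.

**Claim B.** Every wrong edge meets $B$.

A vertex of $L_i\setminus B$ has at least $(0.8-o(1))\lambda\ge t$ neighbours in each of $U_{i-1}$ and $U_{i+1}$. Suppose $xy$ is wrong, with $x\in L_i\setminus B$ and $y\in L_j\setminus B$. Since $j-i\ne\pm1$, there is a walk in $C_g$ from $i$ to $j$ of even length $p$ with $2\le p\le g-3$.

Send $a$ to $x$ and $b$ to $y$. Send each other vertex of level $r$ to the set reached after $r$ steps of the walk. Restrict the lists of the $H'$-neighbours of $a$ to $N(x)$, and those of $b$ to $N(y)$. No list is restricted twice, because $\operatorname{dist}_{H'}(a,b)>2$. This embeds $H$, a contradiction.

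**Exact structure.** By Claim B there are at most $\varepsilon n|B|$ wrong edges, where $\varepsilon=o(1)$. Delete them and apply Lemma 4 with $\ell^2=\lambda^2-\varepsilon n|B|$. Here $\ell=(1-o(1))\lambda$, so every vertex of $B$ has degree less than $1.9\ell$. Hence
$$|B|\le Kg(\lambda-\ell)\le Kg\,\frac{\varepsilon n|B|}{\lambda}=Kg^2\varepsilon|B|.$$
For large $n$ this forces $B=\varnothing$. So there are no wrong edges, and $G$ has a $g$-layering. The equality case of Lemma 4, with $\ell=\lambda$, shows that $G$ is the balanced blow-up of $C_g$. ∎
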